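\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\ric}{\mathrm{r}}
\newcommand{\sch}{\mathrm{h}}
\newcommand{\sca}{\mathrm{s}}
\newcommand{\la}{\lambda}
\newcommand{\sep}{\mathrm{sep}}
\newcommand{\mix}{\mathrm{mix}}

\begin{document}
\title[Harmonic curvature with constant Ricci eigenvalues]
{On harmonic curvature with constant Ricci eigenvalues}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Riemannian manifold has \emph{harmonic curvature} if the divergence of its
curvature tensor vanishes. This holds whenever the Ricci tensor is parallel,
and the converse has been conjectured for homogeneous manifolds. We prove the
conjecture in all dimensions. The argument is local, and only requires the
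Ricci eigenvalues to be constant. When they are not, it bounds the covariant
derivative of the Ricci tensor pointwise in terms of the eigenvalue functions.
\end{abstract}

\maketitle

\section{Introduction}\label{in}
A Riemannian manifold is said to have \emph{harmonic curvature} when its
curvature tensor $R$ has zero divergence \cite[Chapter 16]{besse},
\cite{gray}. Equivalently, the Ricci tensor $\ric$ is a \emph{Codazzi tensor},
meaning that $\nabla\ric$ is totally symmetric. The same requirement imposed
on the Schouten tensor defines manifolds with \emph{harmonic Weyl tensor}.
See formulae (\ref{div}) and (\ref{cot}) in Sect.\,\ref{pr}.

If $\nabla\ric=0$, the curvature is harmonic. The converse fails even for
compact manifolds \cite{mz80}. Whether it holds for \emph{homogeneous}
manifolds is a question dating from the 1980s \cite{datri,TV}, and an
affirmative answer is stated as a conjecture in \cite{AB}. Our first theorem
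settles it.

\begin{thm}\label{homog}
Every locally homogeneous Riemannian manifold with harmonic curvature has
parallel Ricci tensor. The simply connected homogeneous Riemannian manifolds
with harmonic curvature are precisely the Riemannian products of simply
connected homogeneous Einstein manifolds.
\end{thm}

Homogeneity enters the proof only through constancy of the Ricci eigenvalues.
The next three theorems are local: they assume neither compactness, nor
completeness, nor any sign condition on the curvature.

\begin{thm}\label{cnstr}
A Riemannian manifold of dimension $n\ge3$ with harmonic Weyl tensor and
constant Ricci eigenvalues has parallel Ricci tensor, and so it is locally a
Riemannian product of Einstein manifolds.
\end{thm}

\begin{thm}\label{codaz}
Let $b$ be a Codazzi tensor with constant eigenvalues on a Riemannian manifold
$(M,g)$ of dimension $n\ge3$. Then $b$ is parallel if and only if
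$[\mathrm{div}\,R](u,v,w)=0$ whenever $u,v,w$ are eigenvectors of $b$ for
three distinct eigenvalues.

In particular, $b$ is parallel if $g$ has harmonic Weyl tensor, or is locally
conformally Einstein, or is a gradient Ricci soliton.
\end{thm}

\begin{thm}\label{estim}
Let $b$ be a Codazzi tensor, with the eigenvalues $\la_1\le\ldots\le\la_n$, on
a Riemannian manifold of dimension $n\ge3$ with harmonic Weyl tensor. On any
open set where the number of distinct eigenvalues is constant and greater than
one,
\begin{equation}\label{est}
|\nabla b|^2\,\le\,\frac{n\Lambda^2}{\mu^2}\sum_{i=1}^n
\bigl(\mu\,|\nabla d\la_i|+3\,|d\la_i|^2\bigr).
\end{equation}
Here $\Lambda$ and $\mu$ are the largest and the smallest distance between two
distinct eigenvalues at the point in question.
\end{thm}

Theorem~\ref{cnstr} covers all curvature-homogeneous manifolds with harmonic
curvature. In Theorem~\ref{estim} one may take $b=\ric$ whenever the curvature
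is harmonic. The examples in Sect.\,\ref{ex} show that the curvature
hypothesis in Theorem~\ref{estim}, the Hessian terms in (\ref{est}), and
positive definiteness of the metric in Theorem~\ref{homog} are all needed.

Our method resembles the treatment of weakly Einstein K\"ahler surfaces
by Derdzinski, Euh, Kim and Park \cite{DEKP}. They reduce a contraction of $R$
against itself to the action of $R$ on the Ricci tensor. The Ricci identity,
applied to the closed Ricci form, turns that action into second derivatives of
$\ric$ \cite[Sect.\,4--5]{DEKP}. They also solve their curvature condition in
a Ricci eigenframe, after dividing by the difference of the eigenvalues
\cite[Sect.\,9]{DEKP}. We use no theorem of \cite{DEKP}, but our argument has similar
steps, with the Codazzi equation replacing closedness of the Ricci form. The
outcome is Theorem~\ref{divfm}. For constant eigenvalues it equates a partial
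contraction of $R$ against itself, which is a sum of squares, with an
expression linear in $\mathrm{div}\,R$.

We do not know whether, on a compact manifold with harmonic curvature,
constancy of $|\ric|$ alone forces $\ric$ to be parallel.

The conclusion $\nabla\ric=0$ of Theorem~\ref{homog} was obtained by Takagi
\cite{takagi} for conformally flat homogeneous manifolds, by Podest\`a and
Spiro \cite{PS} in dimension four, and by Peng and Qian \cite{PQ} for
homogeneous metrics on spheres and projective spaces. D'Atri \cite{datri}
described left-invariant Codazzi tensors on Lie groups. Aberaouze and Boucetta
\cite{AB} proved the conjecture for left-invariant metrics on solvable Lie
groups and on Lie groups of dimension at most six. Marshall Reber and Terek
\cite{MT} extended D'Atri's description to reductive homogeneous spaces, and
showed that invariant Codazzi tensors on naturally reductive spaces are
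parallel. We are not aware of an earlier proof of the general case. Our
argument relies on a result of Derdzinski and Shen \cite{DS}, reproved below
as Lemma~\ref{dersh}. The origins of the other auxiliary facts are indicated
in Remarks~\ref{known} and~\ref{simpl}.

\section{Notation and preliminaries}\label{pr}
Throughout, $(M,g)$ is a smooth connected Riemannian manifold of dimension
$n\ge3$, with the Levi-Civita connection $\nabla$, Ricci tensor $\ric$, scalar
curvature $\sca$ and Schouten tensor $\sch=\ric-\sca g/(2n-2)$. Our curvature
tensor is
\[
R(v,w)u=\nabla_{[v,w]}u+\nabla_w\nabla_vu-\nabla_v\nabla_wu .
\]
Components refer to a local orthonormal frame $e_1,\dots,e_n$, and
\emph{repeated indices are not summed unless a summation sign is present}.
With $R_{ijkl}=g(R(e_i,e_j)e_k,e_l)$, the sectional curvatures are $R_{ijij}$,
and $\ric_{ij}=\sum_pR_{ipjp}$. The squared norm of a tensor is the sum of the
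squares of all its components.

Indices after a comma denote covariant derivatives, taken from left to right.
Setting $\Gamma_{kij}=g(\nabla_{e_k}e_i,e_j)=-\Gamma_{kji}$ we have, for any
covariant tensor field $Y$,
\begin{equation}\label{cov}
Y_{i_1\ldots i_m,k}=e_k(Y_{i_1\ldots i_m})
-\sum_{a=1}^m\sum_p\Gamma_{ki_ap}\,Y_{i_1\ldots i_{a-1}p\,i_{a+1}\ldots i_m}.
\end{equation}
The Ricci identity for a twice-covariant tensor field $b$ reads
\begin{equation}\label{rid}
b_{ij,kl}-b_{ij,lk}=\sum_p(R_{klpi}b_{pj}+R_{klpj}b_{ip}).
\end{equation}
We write $D=\mathrm{div}\,R$. By the second Bianchi identity,
\begin{equation}\label{div}
D_{ijk}=\sum_lR_{ijkl,l}=\ric_{ki,j}-\ric_{kj,i}.
\end{equation}
In terms of the Cotton tensor $C_{ijk}=\sch_{ki,j}-\sch_{kj,i}$, this becomes
\begin{equation}\label{cot}
D_{ijk}=C_{ijk}+\frac{\delta_{ki}\sca_{,j}-\delta_{kj}\sca_{,i}}{2n-2}.
\end{equation}
\emph{Harmonic curvature} means that $D=0$, and \emph{harmonic Weyl tensor}
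that $C=0$. For $n\ge4$ the latter amounts to $\mathrm{div}\,W=0$, where
\begin{equation}\label{wey}
W_{ijkl}=R_{ijkl}-\frac{\delta_{ik}\sch_{jl}+\delta_{jl}\sch_{ik}
-\delta_{jk}\sch_{il}-\delta_{il}\sch_{jk}}{n-2}.
\end{equation}

\begin{rem}\label{scons}
Contracting (\ref{div}) one sees that $D=0$ implies $d\sca=0$. Hence, by
(\ref{cot}), the curvature is harmonic if and only if $C=0$ and $\sca$ is
constant. For surfaces, which we have excluded, $D=0$ means that the Gaussian
curvature is constant, and Theorem~\ref{homog} is trivial.
\end{rem}

\begin{rem}\label{frame}
Let $b$ be a symmetric $2$-tensor field, and let $M_b$ be the open dense set
of points near which $b$ has a constant number of distinct eigenvalues.
Locally in $M_b$ the eigenvalues are smooth functions, and the eigenspaces
form smooth distributions. Every point of $M_b$ therefore has a neighborhood
carrying a smooth orthonormal frame with $b_{ij}=\la_i\delta_{ij}$, in which
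each equality $\la_i=\la_j$ holds either everywhere or nowhere. If the
eigenvalues are constant, then $M_b=M$.
\end{rem}

\section{Codazzi tensors}\label{ct}
In Sections~\ref{ct}--\ref{pd}, $b$ is an arbitrary Codazzi tensor, that is,
a symmetric $2$-tensor field such that
\[
T_{ijk}=b_{ij,k}\quad\text{is symmetric in }\,i,j,k.
\]
Its eigenvalues need not be constant. We work in a frame chosen as in
Remark~\ref{frame}, and write $i\sim j$ when $\la_i=\la_j$. We call
\begin{itemize}
\item a triple $(i,j,k)$ \emph{separated} if $\la_i,\la_j,\la_k$ are mutually
distinct,
\item a quadruple $(i,j,k,l)$ \emph{mixed} if $i\sim k$, $\,j\sim l$ and
$i\not\sim j$.
\end{itemize}
Sums over all such ordered triples and quadruples are denoted by $\sum_\sep$
and $\sum_\mix$.

Formula (\ref{cov}) gives
$T_{ijk}=\delta_{ij}\la_{i,k}+(\la_i-\la_j)\Gamma_{kij}$. Thus
\begin{equation}\label{tga}
\mathrm{a)}\ \ T_{ijk}=\delta_{ij}\la_{i,k}\ \text{ if }\,i\sim j,\qquad
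\mathrm{b)}\ \ \Gamma_{kij}=\frac{T_{ijk}}{\la_i-\la_j}\ \text{ if }\,
i\not\sim j,
\end{equation}
while (\ref{rid}) takes the form
\begin{equation}\label{ttr}
T_{ijk,l}-T_{ijl,k}=(\la_i-\la_j)R_{ijkl}.
\end{equation}

\begin{lem}[Derdzinski and Shen \cite{DS}]\label{dersh}
If $R_{ijkl}\ne0$ at some point, then either $i\sim k$ and $j\sim l$, or
$i\sim l$ and $j\sim k$.
\end{lem}

\begin{proof}
Let $x=R_{ijkl}$, $y=R_{iklj}$ and $z=R_{iljk}$, so that $x+y+z=0$. Sum
(\ref{ttr}) cyclically over $j,k,l$. The left-hand sides cancel, due to the
symmetry of $T$, which leaves
\[
\la_jx+\la_ky+\la_lz=0.
\]
Interchanging $i$ with $j$ and, at the same time, $k$ with $l$, we get
$\la_ix+\la_ly+\la_kz=0$. The sum of the two equalities is
\begin{equation}\label{sum}
(\la_i+\la_j-\la_k-\la_l)R_{ijkl}=0,
\end{equation}
and this holds for all quadruples of indices. If $x\ne0$, one of $y,z$ is
nonzero as well. By (\ref{sum}), $\la_i+\la_j=\la_k+\la_l$ and, in addition,
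$\la_i+\la_k=\la_l+\la_j$ or $\la_i+\la_l=\la_j+\la_k$. The first alternative
gives $i\sim l$ and $j\sim k$, the second $i\sim k$ and $j\sim l$.
\end{proof}

We record three consequences of Lemma~\ref{dersh}:
\begin{align}
&R_{ijkl}=0\,\text{ identically, for every }l,\text{ if }(i,j,k)
\text{ is separated},\label{van}\\
&\ric_{ij}=\sch_{ij}=0\,\text{ if }\,i\not\sim j,\label{com}\\
&R_{ijkl}=R_{ilkj}\,\text{ if }(i,j,k,l)\text{ is mixed}.\label{sym}
\end{align}
The first two are immediate. In the third one $R_{iklj}=0$ by the lemma, and
so the first Bianchi identity yields $R_{ijkl}=-R_{iljk}=R_{ilkj}$.

\section{Mixed curvature components}\label{mc}
For a mixed quadruple $(i,j,k,l)$ we set
\begin{equation}\label{dfp}
P_{ijkl}=\sum_{p\,\not\sim\,i,j}
\frac{T_{ijp}T_{klp}+T_{ilp}T_{kjp}}{(\la_i-\la_p)(\la_j-\la_p)},
\end{equation}
where $p$ ranges over the indices for which $(i,j,p)$ is separated, and
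\begin{equation}\label{dfe}
E_{ijkl}=\delta_{ik}F^i_{jl}+\delta_{jl}F^j_{ik},\quad\text{with}\quad
F^i_{jl}=\frac{\la_{i,jl}}{\la_i-\la_j}
-\frac{2\la_{i,j}\la_{i,l}}{(\la_i-\la_j)^2}.
\end{equation}
Here $\la_{i,j}$ and $\la_{i,jl}$ are the components of the differential and
the Hessian of the function $\la_i$. In particular, $E=0$ when the eigenvalues
are constant.

\begin{lem}\label{mixed}
For every mixed quadruple, $R_{ijkl}=P_{ijkl}+E_{ijkl}$.
\end{lem}

\begin{proof}
Fix the quadruple, and let $Y=T-g\otimes d\la_i$. By (\ref{tga}-a),
$Y_{pqt}=0$ identically whenever $p\sim q\sim i$, for any $t$. When
$Y_{ikj,l}$ is evaluated from (\ref{cov}), the only remaining terms are thus
\[
Y_{ikj,l}=-\sum_{p\,\not\sim\,i}(\Gamma_{lip}Y_{pkj}+\Gamma_{lkp}Y_{ipj}),
\]
and in these terms the components of $Y$ equal those of $T$. With
$N_p=T_{ijp}T_{klp}+T_{ilp}T_{kjp}$, formula (\ref{tga}-b) now gives
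\[
T_{ijk,l}=\delta_{ik}\la_{i,jl}-\sum_{p\,\not\sim\,i}\frac{N_p}{\la_i-\la_p}.
\]
By (\ref{tga}-a), $\sum_{p\sim j}N_p=2\delta_{jl}\la_{j,i}\la_{j,k}$. Hence
\[
T_{ijk,l}=\delta_{ik}\la_{i,jl}
-\frac{2\delta_{jl}\la_{j,i}\la_{j,k}}{\la_i-\la_j}
-\sum_{p\,\not\sim\,i,j}\frac{N_p}{\la_i-\la_p}.
\]
Interchanging the pairs $(i,k)$ and $(j,l)$ does not affect $N_p$, so that
\[
T_{ijl,k}=\delta_{jl}\la_{j,ik}
-\frac{2\delta_{ik}\la_{i,j}\la_{i,l}}{\la_j-\la_i}
-\sum_{p\,\not\sim\,i,j}\frac{N_p}{\la_j-\la_p}.
\]
Subtract the last equality from the preceding one, use (\ref{ttr}), and divide
by $\la_i-\la_j$.
\end{proof}

\begin{lem}\label{normt}
One has
\begin{equation}\label{nrm}
\sum_\sep T_{ijk}^2=-\frac12\sum_{i\not\sim j}(\la_i-\la_j)^2P_{ijij}.
\end{equation}
\end{lem}

\begin{proof}
For a separated triple, let $x=\la_i-\la_j$, $y=\la_j-\la_k$ and
$z=\la_k-\la_i$. By (\ref{dfp}), the right-hand side of (\ref{nrm}) equals
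$\sum_\sep T_{ijk}^2\,x^3/(xyz)$. Since $T$ is symmetric, we may replace $x^3$
with its cyclic average $(x^3+y^3+z^3)/3$. The latter equals $xyz$, because
$x+y+z=0$.
\end{proof}

\begin{rem}\label{known}
For constant eigenvalues, Lemma~\ref{mixed} is an intrinsic form of the
computation behind Cartan's formula for isoparametric hypersurfaces
\cite{cartan38}. See also \cite{datri} for the left-invariant case.
Lemma~\ref{normt} is then the Bochner-type identity of Berger and Ebin
\cite{BE}, written in an eigenframe.
\end{rem}

The right-hand side of (\ref{nrm}) is linear in $P$ and has no evident sign.
The following identity, proved in Sect.\,\ref{pd}, is quadratic in $P$.

\begin{thm}\label{divfm}
For any Codazzi tensor $b$ on a Riemannian manifold one has, on $M_b$,
\begin{equation}\label{dfm}
\sum_\sep\frac{T_{ijk}D_{ijk}}{\la_i-\la_j}
=-\frac32\sum_\mix R_{ijkl}P_{ijkl}.
\end{equation}
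If the eigenvalues of $b$ are constant, the right-hand side equals
$-\frac32\sum_\mix R_{ijkl}^2$.
\end{thm}

\section{Proof of Theorem~\ref{divfm}}\label{pd}
For a separated triple $(i,j,k)$, let
\begin{equation}\label{dfs}
S_{ijk}=\frac1{(\la_i-\la_k)(\la_j-\la_k)}
\sum_{p\sim i,\ q\sim j}R_{ijpq}T_{pqk}.
\end{equation}
Clearly $S_{ijk}=S_{jik}$. We first show that, for every separated triple,
\begin{equation}\label{dss}
D_{ijk}=(\la_j-\la_i)(S_{ijk}+S_{jki}+S_{kij}).
\end{equation}
By (\ref{van}), the functions $R_{ijkl}$ vanish identically for all $l$.
Therefore (\ref{cov}) expresses $D_{ijk}$ without any derivatives of curvature
components:
\begin{equation}\label{thr}
-D_{ijk}=\sum_{l,p}\Gamma_{lip}R_{pjkl}+\sum_{l,p}\Gamma_{ljp}R_{ipkl}
+\sum_{l,p}\Gamma_{lkp}R_{ijpl}.
\end{equation}
We evaluate the three sums using Lemma~\ref{dersh}, (\ref{tga}-b) and
(\ref{sym}).

In the first sum, $j\not\sim k$, and so only the terms with $l\sim j$ and
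$p\sim k$ can be nonzero. For them, $R_{pjkl}=R_{jplk}=R_{jklp}$. The sum thus
equals
\[
\frac1{\la_i-\la_k}\sum_{l\sim j,\ p\sim k}R_{jklp}T_{lpi}
=(\la_i-\la_j)S_{jki}.
\]
In the second sum, $i\not\sim k$, which leaves the terms with $l\sim i$ and
$p\sim k$. For them, $R_{ipkl}=-R_{iplk}=-R_{iklp}$, and the sum equals
\[
-\frac1{\la_j-\la_k}\sum_{l\sim i,\ p\sim k}R_{iklp}T_{lpj}
=(\la_i-\la_j)S_{ikj}.
\]
The third sum has two kinds of terms: those with $p\sim i$, $l\sim j$, and
those with $p\sim j$, $l\sim i$. As $R_{ijpl}=-R_{ijlp}$, together they give
\[
\Bigl(\frac1{\la_k-\la_i}-\frac1{\la_k-\la_j}\Bigr)
\sum_{p\sim i,\ q\sim j}R_{ijpq}T_{pqk}=(\la_i-\la_j)S_{ijk}.
\]
Since $S_{ikj}=S_{kij}$, this proves (\ref{dss}).

Now multiply (\ref{dss}) by $T_{ijk}/(\la_i-\la_j)$ and sum over all separated
triples. The three resulting sums are equal, $T$ being symmetric. Hence
\[
\sum_\sep\frac{T_{ijk}D_{ijk}}{\la_i-\la_j}=-3\sum_\sep T_{ijk}S_{ijk}
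=-3\sum_{(i,j,p,q)\ \mathrm{mixed}}R_{ijpq}
\sum_{k\,\not\sim\,i,j}\frac{T_{ijk}T_{pqk}}{(\la_i-\la_k)(\la_j-\la_k)}.
\]
By (\ref{sym}), $R_{ijpq}$ is symmetric in $j$ and $q$. We may therefore
replace $T_{ijk}T_{pqk}$ with $(T_{ijk}T_{pqk}+T_{iqk}T_{pjk})/2$, which turns
the inner sum into $P_{ijpq}/2$. This is (\ref{dfm}). The final clause follows
from Lemma~\ref{mixed} with $E=0$.\qed

\begin{rem}\label{simpl}
If $\la_i,\la_j,\la_k$ are simple eigenvalues and $D_{ijk}=0$, then
(\ref{dss}) states that $T_{ijk}$ times a linear combination of three
sectional curvatures is zero. Relations of this kind occur in Derdzinski's
study of harmonic curvature in dimension four \cite{hcf}.
\end{rem}

\section{Proof of Theorem~\ref{codaz}}\label{pc}
The condition imposed on $\mathrm{div}\,R$ in the theorem amounts to
\begin{equation}\label{cnd}
D_{ijk}=0\quad\text{for all separated triples }(i,j,k).
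\end{equation}
If $b$ is parallel, then $T=0$, and (\ref{cnd}) follows from (\ref{dss}).

Conversely, assume (\ref{cnd}). As the eigenvalues are constant,
Theorem~\ref{divfm} gives $R_{ijkl}=0$ for all mixed quadruples. Thus $P=0$ by
Lemma~\ref{mixed}, and Lemma~\ref{normt} shows that $T_{ijk}=0$ for all
separated triples. The remaining components of $T$ vanish by (\ref{tga}-a) and
the symmetry of $T$. Hence $\nabla b=0$.

It remains to verify (\ref{cnd}) in the three cases listed in the theorem. Let
$(i,j,k)$ be separated. By (\ref{cot}),
\begin{equation}\label{dec}
D_{ijk}=C_{ijk},
\end{equation}
which settles the case of harmonic Weyl tensor.

If $g$ is locally conformally Einstein, the conformal transformation rule for
the Cotton tensor gives, locally, $C_{ijk}=\sum_lW_{ijkl}\xi_l$ for some
vector field $\xi$. On the other hand, $W_{ijkl}=0$ for every $l$, by
(\ref{wey}), (\ref{van}) and (\ref{com}). So (\ref{cnd}) follows from
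(\ref{dec}).

Finally, let $\ric+\nabla df$ be a constant multiple of $g$. Then (\ref{div})
and the Ricci identity for $df$ yield $D_{ijk}=\sum_lR_{ijkl}f_{,l}$, which is
zero by (\ref{van}).\qed

\section{Proofs of Theorems~\ref{homog} and~\ref{cnstr}}\label{ph}
Under the assumptions of Theorem~\ref{cnstr} the scalar curvature is constant,
and so $D=0$ by Remark~\ref{scons}. According to (\ref{div}), $\ric$ is then a
Codazzi tensor. Theorem~\ref{codaz}, applied to $b=\ric$, gives
$\nabla\ric=0$. The eigendistributions of $\ric$ are consequently parallel,
and they split $g$, locally, into a Riemannian product of Einstein metrics.
This proves Theorem~\ref{cnstr}.

A locally homogeneous manifold has constant Ricci eigenvalues. The first claim
of Theorem~\ref{homog} thus follows from Theorem~\ref{cnstr} and
Remark~\ref{scons}.

Suppose in addition that $M$ is simply connected and homogeneous, and hence
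complete. By de Rham's theorem, $M$ is the Riemannian product of simply
connected Einstein manifolds tangent to the eigendistributions of $\ric$.
Their Einstein constants are distinct, so that every isometry of $M$ preserves
each of these distributions. It is therefore a product of isometries of the
factors, and the factors are homogeneous. Conversely, a product of homogeneous
Einstein manifolds is homogeneous and has $\nabla\ric=0$, which implies
$D=0$.\qed

\section{Proof of Theorem~\ref{estim}}\label{pe}
Let $\|\cdot\|$ be the Euclidean norm on arrays indexed by mixed quadruples.
Formula (\ref{dec}) holds for any Codazzi tensor, so that the left-hand side
of (\ref{dfm}) vanishes. By Lemma~\ref{mixed},
\[
0=\sum_\mix(P_{ijkl}+E_{ijkl})P_{ijkl},\qquad\text{and hence}\qquad
\|P\|\le\|E\|.
\]
For a fixed $i$, the array $F^i_{jl}$ in (\ref{dfe}), indexed by the pairs
with $j\sim l\not\sim i$, has norm at most
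$|\nabla d\la_i|/\mu+2|d\la_i|^2/\mu^2$. The two summands of $E$ in
(\ref{dfe}) have equal norms. Therefore
\[
\|E\|\le\frac2{\mu^2}\sum_i\bigl(\mu\,|\nabla d\la_i|+2\,|d\la_i|^2\bigr).
\]
The sum on the right-hand side of (\ref{nrm}) has fewer than $n^2$ terms. The
Schwarz inequality now gives
\begin{equation}\label{spt}
\sum_\sep T_{ijk}^2\le\frac{n\Lambda^2}2\,\|P\|
\le\frac{n\Lambda^2}{\mu^2}\sum_i\bigl(\mu\,|\nabla d\la_i|+2\,|d\la_i|^2\bigr).
\end{equation}
In a triple which is not separated, one of the three pairs of indices
corresponds to equal eigenvalues. By (\ref{tga}-a) and the symmetry of $T$,
such triples contribute at most
\[
3\sum_k\sum_{i\sim j}T_{ijk}^2=3\sum_i|d\la_i|^2
\]
to $|\nabla b|^2$. Since $3\le n\Lambda^2/\mu^2$, adding this to (\ref{spt})
we obtain (\ref{est}).\qed

\section{Examples}\label{ex}
Our first example shows that some curvature hypothesis is needed in
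Theorem~\ref{estim}, and in the second part of Theorem~\ref{codaz}. It also
provides an independent check of the sign and the coefficient in (\ref{dfm}).

Let $M$ be Cartan's minimal isoparametric hypersurface in the unit sphere
$S^4$ \cite{cartan39}. It is homogeneous, and its second fundamental form $b$
is a Codazzi tensor with $(\la_1,\la_2,\la_3)=(-\sqrt3,0,\sqrt3)$. The Gauss
equation gives
\[
R_{1212}=R_{2323}=1,\qquad R_{1313}=-2,\qquad\ric=2g-b^2.
\]
By Lemma~\ref{mixed}, $T_{123}^2=3$, so that $b$ is not parallel.
Differentiating $\ric=2g-b^2$ we get $\ric_{ki,j}=-(\la_k+\la_i)T_{ijk}$, and
(\ref{div}) yields $D_{ijk}=(\la_j-\la_i)T_{ijk}$. The left-hand side of
(\ref{dfm}) thus equals $-6\,T_{123}^2=-18$. The right-hand side is
$-\frac32\cdot2\,(1+1+4)=-18$, as required.

Next, the Hessian terms cannot be removed from (\ref{est}). On Euclidean
$3$-space, let $b$ be the Hessian of the function
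$x_1^2+2x_2^2+3x_3^2+x_1x_2x_3$. It is a Codazzi tensor with simple
eigenvalues near the origin. At the origin $b$ is diagonal and $T_{iik}=0$ for
all $i,k$, so that all $d\la_i$ vanish there, while $T_{123}=1$.

Finally, Theorems~\ref{homog} and~\ref{cnstr} fail for indefinite metrics. For
$u>0$, $v\in\mathbb{R}$ and $x\in\mathbb{R}^{n-2}$, the Lorentzian plane wave
\[
g=2\,du\,dv+u^{-2}|x|^2du^2+|dx|^2
\]
is homogeneous \cite{BO}. The $1$-form $du$ is null and parallel, and
$\ric=(2-n)u^{-2}du\otimes du$. All Ricci eigenvalues are therefore zero,
while $\nabla\ric=2(n-2)u^{-3}du\otimes du\otimes du$ is totally symmetric and
nonzero.

\begin{thebibliography}{99}

\bibitem{AB}
I.\,Aberaouze and M.\,Boucetta, \textit{Left invariant Riemannian metrics with
harmonic curvature are Ricci-parallel in solvable Lie groups and Lie groups of
dimension $\le6$}, J. Geom. Phys. \textbf{177} (2022).

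\bibitem{BE}
M.\,Berger and D.\,Ebin, \textit{Some decompositions of the space of symmetric
tensors on a Riemannian manifold}, J. Differential Geom. \textbf{3} (1969),
379--392.

\bibitem{besse}
A.\,L.\,Besse, \textit{Einstein manifolds}, Springer-Verlag, Berlin, 1987.

\bibitem{BO}
M.\,Blau and M.\,O'Loughlin, \textit{Homogeneous plane waves}, Nuclear Phys. B
\textbf{654} (2003), 135--176.

\bibitem{cartan38}
\'E.\,Cartan, \textit{Familles de surfaces isoparam\'etriques dans les espaces
\`a courbure constante}, Ann. Mat. Pura Appl. \textbf{17} (1938), 177--191.

\bibitem{cartan39}
\'E.\,Cartan, \textit{Sur des familles remarquables d'hypersurfaces
isoparam\'etriques dans les espaces sph\'eriques}, Math. Z. \textbf{45}
(1939), 335--367.

\bibitem{datri}
J.\,E.\,D'Atri, \textit{Codazzi tensors and harmonic curvature for left
invariant metrics}, Geom. Dedicata \textbf{19} (1985), 229--236.

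\bibitem{mz80}
A.\,Derdzi\'nski, \textit{Classification of certain compact Riemannian
manifolds with harmonic curvature and non-parallel Ricci tensor}, Math. Z.
\textbf{172} (1980), 273--280.

\bibitem{hcf}
A.\,Derdzinski, \textit{Harmonic curvature in dimension four}, J. Korean Math.
Soc. \textbf{62} (2025).

\bibitem{DEKP}
A.\,Derdzinski, Y.\,Euh, S.\,Kim and J.\,H.\,Park, \textit{On weakly Einstein
K\"ahler surfaces}, arXiv preprint, January 2025.

\bibitem{DS}
A.\,Derdzi\'nski and C.-L.\,Shen, \textit{Codazzi tensor fields, curvature and
Pontryagin forms}, Proc. London Math. Soc. (3) \textbf{47} (1983), 15--26.

\bibitem{gray}
A.\,Gray, \textit{Einstein-like manifolds which are not Einstein}, Geom.
Dedicata \textbf{7} (1978), 259--280.

\bibitem{MT}
J.\,Marshall Reber and I.\,Terek, \textit{Codazzi tensor fields in reductive
homogeneous spaces}, Results Math. \textbf{79} (2024).

\bibitem{PQ}
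C.\,Peng and C.\,Qian, \textit{Homogeneous Einstein-like metrics on spheres
and projective spaces}, Differential Geom. Appl. \textbf{44} (2016), 63--76.

\bibitem{PS}
F.\,Podest\`a and A.\,Spiro, \textit{Four-dimensional Einstein-like manifolds
and curvature homogeneity}, Geom. Dedicata \textbf{54} (1995), 225--243.

\bibitem{takagi}
H.\,Takagi, \textit{Conformally flat Riemannian manifolds admitting a
transitive group of isometries}, T\^ohoku Math. J. \textbf{27} (1975),
103--110.

\bibitem{TV}
F.\,Tricerri and L.\,Vanhecke, \textit{Curvature homogeneous Riemannian
manifolds}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{22} (1989), 535--554.

\end{thebibliography}
\end{document}
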